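\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}
\title[Subgroups of products of free groups]{Quasi-isometric classification of finitely presented\\ subgroups of products of free groups}
\author{Claude}
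\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finitely presented subgroups of direct products of free groups up to quasi-isometry. A complete invariant is the rank of the center together with a subalgebra of a direct sum of real nilpotent Lie algebras. The proof rests on a splitting theorem for quasi-isometries between subdirect products of hyperbolic groups, obtained by adapting the method of Li, Yu, and Zheng for random subsets of a product of trees. We also show that two finitely generated fiber products of free groups are quasi-isometric exactly when the underlying quotients are, and we prove a rigidity theorem for subdirect products of surface groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Subgroups of products of free groups}

Gromov's program \cite{Gro93} calls for the classification of natural families of groups up to quasi-isometry. For direct products of free groups, the answer follows from the product theorem of Kapovich, Kleiner, and Leeb \cite{KKL98}. The subgroups of these products are much more varied. Mihailova \cite{Mih58} encoded an arbitrary finitely presented group in a finitely generated subgroup of a product of two free groups. With three or more factors there are exotic finitely presented subgroups, beginning with those of Stallings \cite{Sta63} and Bieri \cite{Bie76}.

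The algebraic structure of the finitely presented subgroups was determined by Bridson and Miller \cite{BM09} and by Bridson, Howie, Miller, and Short \cite{BHMS13}. This article settles the corresponding geometric problem:
\begin{quote}
\emph{When are two finitely presented subgroups of direct products of free groups quasi-isometric?}
\end{quote}
To our knowledge, these groups have so far been distinguished only by general invariants, such as finiteness properties and Dehn functions; see \cite{Bie76,DERY09,LT20}. We know of no earlier classification even for kernels of homomorphisms to $\Z^r$.

\subsection{Splitting of quasi-isometries}

\begin{notation}
Let $G_1,\dots,G_n$ be non-elementary hyperbolic groups, $n\ge1$. A subgroup $S\le G_1\times\dots\times G_n$ is a \emph{full subdirect product} if it projects onto each $G_i$ and each $L_i=S\cap G_i$ is infinite. Then $L_i$ is normal in $G_i$, and we write
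\[
\pi_i\colon G_i\to Q_i=G_i/L_i,\qquad H=S/(L_1\times\dots\times L_n)\le Q_1\times\dots\times Q_n .
\]
Note that $S$ is the preimage of $H$ and that $H\cap Q_i=1$. We call $(Q_1,\dots,Q_n;H)$ the \emph{quotient system} of $S$. Primed letters refer to a second full subdirect product $S'$.
\end{notation}

A finitely generated $S$ always carries its own word metric. This can be very different from the metric induced by the product: the distortion of a Mihailova subgroup is governed by the Dehn function of the group it encodes \cite{OS01}. Our first theorem says that the word metric nevertheless remembers the ambient product.

\begin{thmx}\label{A}
Let $S\le\prod_{i=1}^nG_i$ and $S'\le\prod_{j=1}^{n'}G_j'$ be finitely generated full subdirect products of non-elementary hyperbolic groups. Let $\phi\colon S\times\Z^k\to S'\times\Z^{k'}$ be a quasi-isometry, and let $\phi_j$ be its $G_j'$-coordinate. Then $n=n'$ and $k=k'$, and there are a permutation $\sigma$, quasi-isometries $\psi_i\colon G_i\to G'_{\sigma(i)}$, and a constant $M$ such that
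\begin{equation}\label{eA}
d\bigl(\phi_{\sigma(i)}(s,z),\psi_i(s_i)\bigr)\le M
\end{equation}
for all $i$ and all $(s,z)\in S\times\Z^k$. The number $M$ and the constants of the $\psi_i$ depend only on the groups and the constants of $\phi$.
\end{thmx}

\subsection{Classification and rigidity}

We call two quotient systems \emph{quasi-isometric} if $n=n'$ and, after reordering, there are quasi-isometries $\theta_i\colon Q_i\to Q_i'$ such that $(\theta_1\times\dots\times\theta_n)(H)$ is at finite Hausdorff distance from $H'$.

\begin{thmx}\label{B}
Let $S$ and $S'$ be as in Theorem~\ref{A}. If $S\times\Z^k$ and $S'\times\Z^{k'}$ are quasi-isometric, then $k=k'$ and the quotient systems are quasi-isometric. If all the $G_i$ and $G_j'$ are free, the converse holds.
\end{thmx}

When $n=2$, the group $H$ is the graph of an isomorphism $Q_1\to Q_2$, and $S$ is the fiber product of $G_1$ and $G_2$ over $Q_1$. Theorem~\ref{B} then takes the following form.

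\begin{cor}
Two finitely generated full subdirect products of two non-abelian free groups are quasi-isometric if and only if $Q_1$ and $Q_1'$ are quasi-isometric.
\end{cor}

Every finitely presented group occurs as $Q_1$ here \cite{Mih58}. So classifying the finitely generated subgroups is at least as hard as classifying all finitely presented groups.

For finitely presented subgroups the answer is algebraic. Such a subgroup $\Gamma$ has a finite-index subgroup $S\times\Z^k$, where $k$ is the rank of the center of $\Gamma$ and $S$ is a finitely presented full subdirect product of $n\ge0$ non-abelian free groups. The groups $Q_i$ are virtually nilpotent, and passing to real Malcev Lie algebras turns the quotient system into an inclusion
\[
\fh\subseteq\fn_1\oplus\dots\oplus\fn_n .
\]
We call this the \emph{Lie datum} of $S$ or of $\Gamma$; details are in Subsection~\ref{s2.2}. Summands equal to zero are kept. An \emph{isomorphism} of Lie data consists of a bijection $\sigma$ of the index sets and Lie algebra isomorphisms $\fn_i\to\fn'_{\sigma(i)}$ whose direct sum maps $\fh$ onto $\fh'$. The next theorem is our main result.

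\begin{thmx}\label{C}
Two finitely presented subgroups of finite direct products of free groups are quasi-isometric if and only if their centers have the same rank and their Lie data are isomorphic.
\end{thmx}

For example, let $\chi\colon F_1\times\dots\times F_n\to\Z^r$ be a homomorphism, where $n\ge3$ and the $F_i$ are finitely generated non-abelian free groups. Let $V_i\subseteq\R^r$ be the span of $\chi(F_i)$, and assume that any $n-2$ of the $V_i$ span $\R^r$. Then $\ker\chi$ is finitely presented.

\begin{cor}\label{coab}
For two such homomorphisms $\chi$ and $\chi'$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\ker\chi$ and $\ker\chi'$ are quasi-isometric;
\item[(ii)] $n=n'$, $r=r'$, and after reordering some $a\in\mathrm{GL}_r(\R)$ satisfies $aV_i=V_i'$ for all $i$;
\item[(iii)] $\ker\chi$ and $\ker\chi'$ have isomorphic subgroups of finite index.
\end{enumerate}
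\end{cor}

Thus, when the $V_i$ are four distinct lines in $\R^2$, their cross-ratio up to reordering is a complete quasi-isometry invariant of the kernel.

For products of closed surface groups we obtain a rigidity theorem. It applies, for instance, to the K\"ahler groups of Dimca, Papadima, and Suciu \cite{DPS09}. A \emph{surface group} will mean the fundamental group of a closed orientable surface of genus at least two.

\begin{thmx}\label{D}
Let $S$ be a finitely generated full subdirect product of $n$ surface groups, with every $Q_i$ infinite. Let $\Lambda$ be a finitely generated group quasi-isometric to $S$. Then a finite-index subgroup of $\Lambda$ maps with finite kernel onto a full subdirect product $S'$ of $n$ surface groups. If $S$ is finitely presented, then $S$ and $S'$ have isomorphic Lie data.
\end{thmx}

Some hypothesis on the $Q_i$ is needed, since a product of two surface groups is quasi-isometric to an irreducible lattice in $\mathrm{PSL}_2(\R)^2$. We do not address the converse part of Theorem~\ref{B} for surface groups.

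\subsection{Background and related work}

The strategy for Theorem~\ref{A} comes from the work of Li, Yu, and Zheng \cite{LYZ26}, which builds on that of Eskin \cite{Esk98}. They prove that a quasi-isometric embedding still splits when it is defined only on a Bernoulli subset of a product of two trees. A union bound shows that the map is a graded quasi-isometric embedding on the flats through a given point. Singular rays then yield data at infinity that depend on only one coordinate, and the factor maps are recovered from these data.

We follow these three steps with a different source of randomness. Our subset is deterministic, and there is no a priori linear lower bound on ambient distances between image points. We obtain a graded lower bound by restricting the map to a product of sparse random subtrees. The principle that exponential growth forces undistorted directions goes back to Gromov \cite[\S7.E]{Gro93}. Bensaid \cite{Ben22} used it to prove monotonicity of rank under coarse embeddings; see also Hagen and Sisto \cite{HS26}. In the asymptotic cone we use Bowditch's extension \cite{Bow16,Bow18} of \cite{KKL98} to embeddings. For recent results on quasi-isometric embeddings of right-angled Artin groups, see Bader, Bensaid, and Petyt \cite{BBP26}.

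The converse in Theorem~\ref{B} combines Tietze moves with Papasoglu's bi-Lipschitz maps between trees \cite{Pap95}, which are used as in the treatment of free products by Papasoglu and Whyte \cite{PW02}. For Theorem~\ref{C} we use bounded higher differences, in the tradition of Hyers \cite{Hye61}, and we average the cocycle of a quasi-isometry over an amenable group, an idea due to Shalom \cite{Sha04}. No result on the quasi-isometric classification of nilpotent groups is needed.

\subsection{Plan of the article}

Section~\ref{s2} collects the results we quote and defines the Lie datum. Section~\ref{s3} contains the probabilistic estimate, and Section~\ref{s4} studies the images of singular rays. Theorem~\ref{A} is proved in Section~\ref{s5}, Theorem~\ref{B} in Section~\ref{s6}, Theorem~\ref{C} in Section~\ref{s7}, and Theorem~\ref{D} in Section~\ref{s8}. Two elementary estimates are placed in the appendix.

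\section{Preliminaries}\label{s2}

\subsection{Metric conventions and products of trees}

Metrics on groups are left-invariant, and products carry the sum metric. The word metric on $Q_i$ is taken with respect to the images of the generators of $G_i$. Two maps are \emph{close} if they are at bounded distance. The \emph{constants} of a quasi-isometry include the constant of coarse surjectivity.

We write $(x|y)_w=\frac12\bigl(d(w,x)+d(w,y)-d(x,y)\bigr)$. A space is \emph{$\delta$-hyperbolic} if
\begin{equation}\label{hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta
\end{equation}
for all $w,x,y,z$. Asymptotic cones of hyperbolic graphs are complete $\R$-trees.

\begin{theorem}[Bowditch {\cite{Bow16}, \cite[\S4]{Bow18}}]\label{bow}
Let $X_1,\dots,X_n,X_1',\dots,X_n'$ be complete $\R$-trees, and suppose that every point of every $X_i$ has valence at least three. Then every bi-Lipschitz embedding $\prod X_i\to\prod X_j'$ is a product of embeddings $X_i\to X'_{\sigma(i)}$ for some permutation $\sigma$.
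\end{theorem}

The conclusion can also be phrased by saying that the embedding preserves medians. Indeed, a median-preserving map from a product to a tree depends on only one coordinate, and injectivity forces every coordinate to be used.

\subsection{The Lie datum}\label{s2.2}

Let $\Gamma$ be a finitely presented subgroup of a finite product of free groups. Replace each factor by the projection of $\Gamma$, and discard, one at a time, the factors that $\Gamma$ meets trivially. Then $\Gamma\le F_1\times\dots\times F_n\times\Z^k$ with each $F_i$ non-abelian. The center of $\Gamma$ is $C=\Gamma\cap\Z^k$, which has finite index in $\Z^k$. With $S=\Gamma\cap\prod F_i$, the subgroup $\Gamma\cap(\prod F_i\times C)=S\times C$ has finite index in $\Gamma$. Hence $S$ is finitely presented, and it is a full subdirect product of finite-index subgroups of the $F_i$.

\begin{theorem}[\cite{BM09,BHMS13}]\label{vsp}
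A full subdirect product of finitely generated non-abelian free groups or surface groups is finitely presented if and only if its projection to $G_i\times G_j$ has finite index for all $i\ne j$.
\end{theorem}

Let $S$ satisfy these conditions. The images in $Q_i$ of the groups $\ker(H\to Q_j)$, $j\ne i$, have finite index. An iterated commutator of $n-1$ elements of their intersection lifts to an element of $H$ that is trivial in every $Q_j$ with $j\neq i$. Since $H\cap Q_i=1$, it follows that $Q_i$ is virtually nilpotent.

Choose torsion-free nilpotent subgroups $P_i\le Q_i$ of finite index, and put
\[
H_0=H\cap\textstyle\prod P_i,\qquad K_i=\ker(H_0\to P_i).
\]
We use the following facts from \cite[Chapter~II]{Rag72}. A finitely generated torsion-free nilpotent group is a cocompact lattice in a unique simply connected nilpotent Lie group, its \emph{completion}. Homomorphisms to simply connected nilpotent Lie groups extend uniquely to the completion. Completion preserves injections and kernels, and is unchanged on passing to a subgroup of finite index. Also, a simply connected nilpotent Lie group has no nontrivial bounded subgroup.

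Let $N_i$ and $\bH\le\prod N_i$ be the completions of $P_i$ and $H_0$. Their Lie algebras form the Lie datum. By Theorem~\ref{vsp} and $H\cap Q_i=1$,
\begin{gather}
K_iK_j\text{ has finite index in }H_0\text{ for }i\ne j,\label{pairs}\\
\bH\text{ projects onto each }N_i,\text{ and }\bH\cap N_i=1.\label{red}
\end{gather}

\section{Random subtrees and graded embeddings}\label{s3}

In this section we show that a Lipschitz map with small fibers on a product of trees satisfies a graded lower bound on a random product of subtrees (Proposition~\ref{random}).

\begin{notation}
Let $\B$ be the rooted binary tree of finite words in $0$ and $1$. Write $|u|$ for the length of $u$ and $u\wedge v$ for the longest common prefix. Let $\A\subseteq\B$ be the subtree of words in which the letter $1$ occurs only at positions $1,4,9,16,\dots$. It has at most $(R+1)2^{\sqrt R}$ vertices of length at most $R$.

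For $w\in\B^n$ put $|w|=\sum|w_i|$, and let $o$ be the root of $\B^n$. Let $e_iu$ be the point with $i$th coordinate $u$ and all other coordinates empty. These points form the \emph{$i$th axis}.

Fix hyperbolic groups $Y_1,\dots,Y_m$ and put $Y=\prod Y_j$. Fix $D\ge2$ such that balls of radius $s$ in $Y$ have at most $D^s$ points, and set $c=(4n\log_2D)^{-1}$.
\end{notation}

\begin{definition}
Let $\kappa\geq1$. A map $f\colon\B^n\to Y$ is \emph{$\kappa$-admissible} if it is $\kappa$-Lipschitz and
\[
\#\{w:|w|\le R,\ f(w)=y\}\le\kappa R^\kappa\qquad\text{for all }y\in Y,\ R\ge1 .
\]
A map $h\colon\A^n\to Y$ is \emph{$(\kappa,R_0)$-graded} if it is $\kappa$-Lipschitz and, for every integer $R\ge R_0$,
\begin{equation}\label{graded}
d(h(a),h(b))\ge c\bigl(d(a,b)-R^{2/3}\bigr)\qquad\text{whenever }|a|,|b|\le R .
\end{equation}
\end{definition}

Let $g=(g_1,\dots,g_n)$, where the $g_i$ are independent Haar-distributed automorphisms of $\B$.

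\begin{prop}\label{random}
For each $\kappa$ there is $R_0$ such that, for every $\kappa$-admissible $f$, the map $f\circ g|_{\A^n}$ is $(\kappa,R_0)$-graded with probability at least $2/3$. Almost surely it is $(\kappa,R_0')$-graded for some $R_0'$.
\end{prop}

\begin{proof}
Fix $a,b\in\A^n$ with $|a|,|b|\le R$ and $t=d(a,b)\ge R^{2/3}$. After exchanging $a$ and $b$ if necessary, there is $i$ such that $\ell=|b_i|-|a_i\wedge b_i|\ge t/(2n)$. Given $g(a)$, the vertex $g_i(b_i)$ is uniformly distributed on a set of at least $2^{\ell-1}$ vertices. So each value of $g(b)$ has conditional probability at most $2^{1-t/(2n)}$.

At most $\kappa R^\kappa D^{ct}=\kappa R^\kappa2^{t/(4n)}$ points $w$ with $|w|\le R$ are mapped within $ct$ of $f(ga)$. Therefore
\[
\mathbb P\bigl(d(f(ga),f(gb))\le ct\bigr)\le2\kappa R^\kappa2^{-t/(4n)} .
\]
Pairs with $d(a,b)<R^{2/3}$ satisfy \eqref{graded} trivially. Hence \eqref{graded} fails at the radius $R$ with probability at most
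\[
(R+1)^{2n}\,2^{2n\sqrt R}\cdot2\kappa R^\kappa\,2^{-R^{2/3}/(4n)} .
\]
This bound is summable in $R$ and independent of $f$, which gives both assertions.
\end{proof}

\section{Images of singular rays}\label{s4}

The goal of this section is the following statement. It says that, when $m=n$, one coordinate of $f(o)$ is coarsely determined by the behavior of $f$ far out along a single axis.

\begin{prop}\label{axis}
If an admissible map $\B^n\to Y$ exists, then $m\ge n$. If $m=n$, one can assign to each admissible $f$ a permutation $\sigma_f$ with the following property. If $f$ and $f'$ are $\kappa$-admissible and their restrictions to the $i$th axis are close, then $\sigma_f(i)=\sigma_{f'}(i)$, and for this index $j$,
\[
d\bigl(f_j(o),f_j'(o)\bigr)\le M,
\]
where $M$ depends only on $\kappa$ and $Y$.
\end{prop}

It is essential that $M$ does not depend on the distance between the two restrictions. We first treat graded maps.

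\begin{lemma}\label{cone}
If a graded map $\A^n\to Y$ exists, then $m\ge n$. Suppose $m=n$. For all $\kappa,R_0$ there is $R_1$ such that every $(\kappa,R_0)$-graded $h$ admits a permutation $\sigma$ with the following properties. For all $i$, all integers $R\ge R_1$, and all $u,v\in\A$ with $|u|,|v|\le R$,
\begin{align}
\textstyle\sum_{j\ne\sigma(i)}d\bigl(h_j(e_iu),h_j(o)\bigr)&\le cR/8,\label{c1}\\
\bigl(h_{\sigma(i)}(e_iu)\,\big|\,h_{\sigma(i)}(e_iv)\bigr)_{h_{\sigma(i)}(o)}&\le cR/8\qquad\text{if }|u\wedge v|\le3,\label{c2}\\
d\bigl(h_{\sigma(i)}(e_iu),h_{\sigma(i)}(o)\bigr)&\ge cR/2\qquad\text{if }|u|=R.\label{c3}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Take $(\kappa,R_0)$-graded maps $h^l$, integers $r_l\to\infty$, and a nonprincipal ultrafilter $\omega$. Rescale by $1/r_l$, with base points $o$ and $h^l(o)$. By \eqref{graded}, the ultralimit is a bi-Lipschitz embedding $h^\omega\colon\A_\omega^n\to\prod Y_{j,\omega}$ between products of complete $\R$-trees.

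A vertex of $\A$ of length $O(r_l)$ is followed by two branching levels within distance $O(\sqrt{r_l})$. So every point of $\A_\omega$ has valence at least four. The domain of $h^\omega$ contains an $n$-cube, while compact subsets of the target have topological dimension at most $m$. Thus $m\ge n$.

\textbf{Step 2.} Let $m=n$. We claim that there is $R_1$ such that, for every $h$ and every $R\ge R_1$, some permutation $\sigma_R$ satisfies \eqref{c1} and \eqref{c2}. Otherwise choose $h^l$ and $r_l\to\infty$ for which no permutation works. By Theorem~\ref{bow}, $h^\omega$ is a product of embeddings, with some permutation $\sigma$.

For each $l$ choose a violation of \eqref{c1} or \eqref{c2} for this $\sigma$, and pass to the ultralimit. In the limit, the left side of \eqref{c1} is zero because $h^\omega$ is a product. The left side of \eqref{c2} is also zero, because the root lies on the segment $[u_\omega,v_\omega]$ and an embedding of $\R$-trees maps segments to segments. But one of these limits is at least $c/8$. This proves the claim.

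\textbf{Step 3.} We may assume $R_1\ge\max\{R_0,64\}$. For $|u|=R\ge R_1$, inequality \eqref{graded} gives
\[
d(h(e_iu),h(o))\ge3cR/4 .
\]
If $\sigma_R(i)\ne\sigma_{R+1}(i)$, then \eqref{c1} at the radii $R$ and $R+1$ would bound this distance by $c(2R+1)/8$, which is impossible. So $\sigma_R$ is independent of $R$. The same lower bound and \eqref{c1} give \eqref{c3}.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{axis}]
The inequality $m\ge n$ follows from Proposition~\ref{random} and Lemma~\ref{cone}. Let $m=n$. Consider the three rays
\[
\xi_1=00000\dots,\qquad\xi_2=10000\dots,\qquad\xi_3=00010\dots
\]
in $\A$, each continued by zeros. Write $\xi_a(t)$ for the prefix of length $t$.

For almost every $g$, Lemma~\ref{cone} assigns a permutation $\sigma^g$ to $f\circ g$. By \eqref{c1} and \eqref{c3}, $\sigma^g(i)$ is the unique index $j$ such that
\begin{equation}\label{type}
\liminf_{t\to\infty}\ t^{-1}d\bigl(f_j(e_i\,g_i\xi_1(t)),f_j(o)\bigr)\ge c/2 .
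\end{equation}
Thus $\sigma^g(i)$ is a measurable function of $g_i$ alone. The random variables $\sigma^g(1),\dots,\sigma^g(n)$ are therefore independent, and they are almost surely distinct. Their supports are then $n$ disjoint nonempty subsets of $\{1,\dots,n\}$. So $\sigma^g$ is almost surely equal to a fixed permutation $\sigma_f$.

Suppose $f$ and $f'$ are close on the $i$th axis. Then $\sigma_f(i)=\sigma_{f'}(i)=j$ by \eqref{type}. By Proposition~\ref{random}, there is a single $g$ for which $f\circ g$ and $f'\circ g$ are both $(\kappa,R_0)$-graded, with permutations $\sigma_f$ and $\sigma_{f'}$. Put
\[
y^a_t=f_j(e_i\,g_i\xi_a(t)),\qquad z^a_t=f_j'(e_i\,g_i\xi_a(t)),\qquad a=1,2,3 .
\]
By \eqref{c2}, \eqref{c3}, and Lemma~\ref{app1}, there is $C=C(\kappa,Y)$ such that $f_j(o)$ is a $C$-center of the three sequences $(y^a_t)$, and $f'_j(o)$ is a $C$-center of the $(z^a_t)$, in the sense of the appendix. Since $\sup_td(y^a_t,z^a_t)<\infty$, Lemma~\ref{app2} gives the required bound.
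\end{proof}

\section{The factor maps}\label{s5}

We now prove Theorem~\ref{A}, and then show that the factor maps descend to the quotients $Q_i$.

\begin{proof}[\bf Proof of Theorem~\ref{A}]
\textbf{Step 1: admissible maps.} An infinite normal subgroup of a non-elementary hyperbolic group contains a free group of rank two. Choose a basis $a_i,b_i$ of such a subgroup of $L_i$. For $u\in\prod G_i$ define
\[
\iota_u\colon\B^n\to\textstyle\prod L_i\le S\times\Z^k,\qquad\iota_u(w)=\bigl(u_i\,w_i(a_i,b_i)\,u_i^{-1}\bigr)_i ,
\]
where $w_i(a_i,b_i)$ is obtained by substituting $a_i$ for $0$ and $b_i$ for $1$. This map is injective and Lipschitz for the word metric of $S$. Let $Y=\prod G_j'$ and $\Phi=(\phi_1,\dots,\phi_{n'})\colon S\times\Z^k\to Y$. For $x\in S\times\Z^k$ put
\[
f^u(w)=\Phi(\iota_u(w)),\qquad f_x(w)=\Phi(x\,\iota_1(w)).
\]

The maps $f_x$ are Lipschitz, uniformly in $x$. When $|w|\le R$, the $\Z^{k'}$-coordinate of $\phi(x\iota_1(w))$ takes $O(R^{k'})$ values, and the fibers of $\phi$ have bounded cardinality. So the $f_x$ are $\kappa$-admissible, with $\kappa$ depending only on the groups and the constants of $\phi$. Likewise each $f^u$ is admissible, with a constant depending on $u$. Proposition~\ref{axis} gives $n'\ge n$, and by symmetry $n'=n$.

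\textbf{Step 2: the permutation.} The restriction of $f^u$ to the $i$th axis depends only on $u_i$, and hence so does $\sigma_{f^u}(i)$. Changing one coordinate of $u$ therefore changes at most one value of the permutation $\sigma_{f^u}$, so it changes none. Thus $\sigma=\sigma_{f^u}$ is independent of $u$. We reorder the $G'_j$ so that $\sigma=\mathrm{id}$.

For $x=(s,z)$ we have $x\,\iota_1(w)=\iota_s(w)\,x$. So $f_x$ is close to $f^s$, and $\sigma_{f_x}=\mathrm{id}$. If $x'=(s',z')$ and $s_i=s_i'$, then $f_x$ and $f_{x'}$ are close on the $i$th axis. By Proposition~\ref{axis},
\[
d(\phi_i(x),\phi_i(x'))\le M .
\]

\textbf{Step 3: the maps $\psi_i$.} For $g\in G_i$ choose $s\in S$ with $s_i=g$, and put $\psi_i(g)=\phi_i(s,0)$. Then \eqref{eA} holds. Each generator of $G_i$ lifts to $S$, so $\psi_i$ is Lipschitz.

Apply the same argument to a coarse inverse of $\phi$, obtaining a permutation $\tau$ and maps $\bar\psi_i$. Then $\bar\psi_i\psi_i(s_i)$ is uniformly close to $s_{\tau(i)}$ for $s\in S$. Letting $s$ range over the infinite group $L_{\tau(i)}$ shows that $\tau(i)=i$. So $\bar\psi_i\psi_i$ is close to the identity, and by symmetry so is $\psi_i\bar\psi_i$. All constants depend only on the groups and the constants of $\phi$.

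Finally, by \eqref{eA}, $\phi$ maps $\{1\}\times\Z^k$ into the product of a finite subset of $S'$ with $\Z^{k'}$. Comparing growth gives $k\le k'$, and by symmetry $k=k'$.
\end{proof}

\begin{lemma}\label{descend}
In the setting of Theorem~\ref{A} with $\sigma=\mathrm{id}$, there are quasi-isometries $\theta_i\colon Q_i\to Q_i'$ such that $\theta_i\pi_i$ is close to $\pi_i'\psi_i$. All constants depend only on the groups and the constants of $\phi$. Moreover, $(\prod\theta_i)(H)$ is at finite Hausdorff distance from $H'$.
\end{lemma}

\begin{proof}
Let $g\in G_i$ and $l\in L_i$, and choose $s\in S$ with $s_i=g$. By \eqref{eA}, the element $v=\Phi(s,0)^{-1}\Phi(sl,0)$ of $S'$ has $j$th coordinate of length at most $2M$ for each $j\ne i$. So $v$ lies in one of finitely many fixed cosets of $L_i'$. Hence $d(\pi_i'\psi_i(g),\pi_i'\psi_i(gl))$ is uniformly bounded.

It follows that $\pi_i'\psi_i$ is close to a map $\theta_i\pi_i$, and $\theta_i$ is Lipschitz. The same construction for $\bar\psi_i$ gives a coarse inverse. By \eqref{eA} and the coarse surjectivity of $\phi$, the set $(\prod\psi_i)(S)$ is at finite Hausdorff distance from $S'$ in $\prod G'_i$. Projecting to $\prod Q_i'$ gives the last assertion.
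\end{proof}

\section{Lifting quasi-isometries to free groups}\label{s6}

For free factors, Lemma~\ref{descend} can be reversed. This will complete the proof of Theorem~\ref{B}.

\begin{prop}\label{lift}
Let $\pi\colon F\to Q$ and $\pi'\colon F'\to Q'$ be epimorphisms with nontrivial kernels from finitely generated non-abelian free groups. For every quasi-isometry $\theta\colon Q\to Q'$ there is a quasi-isometry $\psi\colon F\to F'$ such that $\pi'\psi$ is close to $\theta\pi$.
\end{prop}

In this section graphs are connected and of bounded degree, and they may have loops and multiple edges. Let $\nu$ be a bounded function from the vertices of a graph $Z$ to $\{2,3,\dots\}$. Let $Z^\nu$ be obtained by attaching $\nu(z)$ new loops at each vertex $z$, and let $T(Z,\nu)$ be its universal cover. We identify the vertices of $T(Z,\nu)$ with reduced edge paths from a base vertex, and we write $p$ for the endpoint map. A map $\psi$ between two such trees \emph{covers} a map $\theta$ between the graphs if $p\psi$ is close to $\theta p$. For quasi-isometries, this relation is preserved by compositions and coarse inverses.

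\begin{lemma}\label{loops}
There is a quasi-isometry $T(Z,\nu)\to T(Z,2)$ covering the identity of $Z$.
\end{lemma}

\begin{proof}
By \cite{Pap95}, for each $r\ge2$ there is a bi-Lipschitz bijection $\beta_r$ from the free group of rank $r$ to the free group of rank two. After a translation, $\beta_r(1)=1$.

A reduced path in $Z^\nu$ is uniquely of the form $q_0w_1q_1\cdots w_lq_l$. Here the $q_j$ are reduced paths in $Z$, nontrivial for $0<j<l$, and $w_j$ is a nontrivial reduced word in the new loops at a vertex $z_j$. Replace each $w_j$ by $\beta_{\nu(z_j)}(w_j)$. This defines a bijection of vertex sets that preserves endpoints.

Appending an edge of $Z$ to a path appends the same edge to its image. Appending a new loop changes only the final, possibly trivial, loop word, and moves the image a bounded distance. The same holds for the inverse, so the bijection is bi-Lipschitz.
\end{proof}

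\begin{lemma}\label{tietze}
Every quasi-isometry $\theta\colon Z\to Z'$ is covered by a quasi-isometry $T(Z,2)\to T(Z',2)$.
\end{lemma}

\begin{proof}
Let $\bar\theta$ be a coarse inverse. Form a graph $W$ from $Z\sqcup Z'$ by joining each vertex $z$ of $Z$ to $\theta(z)$, and each vertex $v$ of $Z'$ to $\bar\theta(v)$. It has bounded degree. Define $r\colon W\to Z$ on vertices as the identity on $Z$ and as $\bar\theta$ on $Z'$, and define $r'\colon W\to Z'$ symmetrically. Both are quasi-isometries, and $r'|_Z=\theta$. By symmetry and Lemma~\ref{loops}, it suffices to cover $r$ by a quasi-isometry $T(W,2)\to T(Z,\nu)$ for some $\nu$.

For a vertex $v$ of $Z'$, let $t_v$ be the added edge from $\bar\theta(v)$ to $v$. For a vertex $v$ of $Z$, let $t_v$ be the trivial path. Consider the edges of $W^2$ that are not in $Z$ and are not among the $t_v$, and orient them. For each such edge $e$, from $u$ to $v$, choose a shortest path $q_e$ in $Z$ from $r(u)$ to $r(v)$, and attach a loop $\ell_e$ to $Z$ at $r(u)$. The $q_e$ have bounded length, and the resulting graph is $Z^\nu$ for a bounded $\nu\ge2$.

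Define $\alpha\colon W^2\to Z^\nu$ and $\beta\colon Z^\nu\to W^2$ to be the identity on $Z$, with $\alpha$ collapsing each $t_v$, and
\[
\alpha(e)=\ell_e\,q_e,\qquad\beta(\ell_e)=t_u\,e\,t_v^{-1}q_e^{-1}.
\]
With a base vertex in $Z$, these induce Lipschitz maps on reduced paths. The composition $\alpha\beta$ is the identity, and $\beta\alpha$ sends a path $\gamma$ ending at $v$ to the reduction of $\gamma t_v^{-1}$. So $\alpha$ induces a quasi-isometry covering $r$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{lift}]
Choose a free subgroup $A\le\ker\pi$ of rank two. By M.~Hall's theorem \cite{Hal49}, a finitely generated subgroup of $F$ is a free factor of a subgroup of finite index. So $F$ has a finite-index subgroup $A*B$. Let $Z$ be the Cayley graph of $\pi(B)$ with respect to the image of a basis of $B$, keeping loops and multiple edges. The Cayley tree of $A*B$ is $T(Z,2)$, and its endpoint map is $\pi$. The inclusions $A*B\to F$ and $\pi(B)\to Q$ are quasi-isometries. Do the same for $\pi'$, and apply Lemma~\ref{tietze}.
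\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{B}]
The first assertion follows from Theorem~\ref{A} and Lemma~\ref{descend}. For the converse, lift each $\theta_i$ to $\psi_i$ by Proposition~\ref{lift}, and put $\Psi=\prod\psi_i$. Since $S$ is the preimage of $H$, we have $d(g,S)=d((\prod\pi_i)(g),H)$ for $g\in\prod G_i$, and similarly for $S'$. So $\Psi$ maps $S$ into a bounded neighborhood of $S'$, and its coarse inverse maps $S'$ into a bounded neighborhood of $S$.

Composing with nearest-point maps gives $\phi\colon S\to S'$ and $\bar\phi\colon S'\to S$. As $s,t$ range over adjacent elements of $S$, the elements $\phi(s)^{-1}\phi(t)$ lie in a bounded subset of $\prod G_i'$, hence in a finite subset of $S'$. So $\phi$ is Lipschitz for the word metrics. For the same reason $\bar\phi$ is Lipschitz, and both compositions are close to the identity. Thus $\phi$ is a quasi-isometry.
\end{proof}

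\section{Quasi-isometries to homomorphisms}\label{s7}

In this section we show that a quasi-isometry between nilpotent quotient systems is close to an isomorphism, and we deduce Theorem~\ref{C}. A map $\Theta$ from $H_0$ to a Lie group has \emph{bounded increments} if $\{\Theta(x)^{-1}\Theta(x\gamma):x\in H_0\}$ is relatively compact for each $\gamma\in H_0$.

\begin{prop}\label{nil}
Let $H_0$ be a finitely generated torsion-free nilpotent group with normal subgroups $K_1,\dots,K_n$ satisfying \eqref{pairs}. Let $\bH'\le\prod N_i'$ be simply connected nilpotent Lie groups satisfying \eqref{red}, with projections $p_i\colon\bH'\to N_i'$. Suppose that $\Theta\colon H_0\to\bH'$ has bounded increments and that, for each $i$,
\begin{equation}\label{fib}
\bigl\{p_i\bigl(\Theta(x)^{-1}\Theta(xk)\bigr):x\in H_0,\ k\in K_i\bigr\}\quad\text{is relatively compact.}
\end{equation}
Then $\Theta$ is close to a homomorphism.
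\end{prop}

We begin with a statement about vector-valued functions.

\begin{lemma}\label{diff}
Let $H_0$ and the $K_i$ be as above, and let $V$ be a finite-dimensional normed space. Suppose that $z_i\colon H_0\to V$ factors through $H_0/K_i$ and has bounded increments, and that $\sum_iz_i$ is bounded. Then each $z_i$ is close to a homomorphism.
\end{lemma}

\begin{proof}
We treat $z_1$. Write $\Delta_\gamma u(x)=u(x\gamma)-u(x)$, and let $H_1=\bigcap_{j\ge2}K_1K_j$, which has finite index in $H_0$. If $u$ factors through $H_0/K_j$, then so does $\Delta_\gamma u$, and it depends only on $\gamma K_j$. Given $\gamma_2,\dots,\gamma_n\in H_1$, choose $k_j\in K_j\cap\gamma_jK_1$. The operator $\Delta_{k_n}\cdots\Delta_{k_2}$ annihilates $z_2,\dots,z_n$. Applying it to $\sum z_i$ gives
\[
\|\Delta_{\gamma_n}\cdots\Delta_{\gamma_2}z_1\|_\infty\le C,
\]
with $C$ independent of the $\gamma_j$.

Next, suppose that $u$ is bounded and $\|\Delta_a\Delta_bu\|_\infty\le C$ for all $a,b\in H_1$. Then each term of
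\[
u(xb^l)-u(x)=\sum_{t=0}^{l-1}\Delta_bu(xb^t)
\]
is within $C$ of $\Delta_bu(x)$. Dividing by $l$ and letting $l\to\infty$ gives $\|\Delta_bu\|_\infty\le C$.

Every difference of $z_1$ of order at least one is a bounded function. So we can lower the order repeatedly, until we find that $\Delta_a\Delta_bz_1$ is bounded uniformly in $a,b\in H_1$. (For $n\le3$ this is immediate.) Evaluating at the identity shows that $z_1(ab)-z_1(a)-z_1(b)$ is bounded on $H_1\times H_1$.

A quasimorphism of an amenable group is close to a homomorphism. Thus $z_1|_{H_1}$ is close to a homomorphism $\lambda$, which extends to the completion of $H_1$ and hence to $H_0$. The function $z_1-\lambda$ has bounded increments and is bounded on $H_1$, so it is bounded.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{nil}]
We use induction on $\dim\bH'$, the case of dimension zero being trivial. Let $Z$ and $Z_i$ be the centers of $\bH'$ and $N_i'$. They are vector groups, and $Z=\bH'\cap\prod Z_i$ because the $p_i$ are onto.

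\textbf{Step 1: dividing by the center.} The inclusion $\bH'/Z\le\prod N_i'/Z_i$ again satisfies \eqref{red}. Indeed, if $h\in\bH'$ has $p_j(h)\in Z_j$ for all $j\ne i$, then $[h,\bH']\subseteq\bH'\cap N_i'=1$, so $h\in Z$. By induction, $\Theta$ modulo $Z$ is close to a homomorphism $\alpha\colon H_0\to\bH'/Z$. After multiplying $\Theta$ on the right by a bounded function, which preserves the hypotheses, we may assume that $\Theta$ lifts $\alpha$ exactly.

\textbf{Step 2: averaging.} Put $b(x,\gamma)=\Theta(x)^{-1}\Theta(x\gamma)$. For fixed $\gamma$, this is a bounded function of $x$ with values in the coset $\alpha(\gamma)$, which is an affine space over $Z$. Let $\mu$ be a right-invariant mean on $H_0$, and define
\[
\beta(\gamma)=b(1,\gamma)\cdot\mu_x\bigl(b(1,\gamma)^{-1}b(x,\gamma)\bigr).
\]
Since $Z$ is central, averaging the identity $b(x,\gamma\gamma')=b(x,\gamma)\,b(x\gamma,\gamma')$ shows that $\beta\colon H_0\to\bH'$ is a homomorphism. It lifts $\alpha$. By \eqref{fib} and the formula for $\beta$, the subgroup $p_i\beta(K_i)$ is bounded, hence trivial.

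\textbf{Step 3: the central error.} Write $\Theta(x)=\beta(x)z(x)$ with $z(x)\in Z$, and put $z_i=p_iz$. Then
\[
b(x,\gamma)=\beta(\gamma)\cdot\Delta_\gamma z(x).
\]
So $z$ has bounded increments. By \eqref{fib} and Step~2, $\Delta_kz_i$ is bounded uniformly in $k\in K_i$. Thus $z_i$ is close to a function $\hat z_i\colon H_0\to Z_i$ that factors through $H_0/K_i$.

Let $q$ be the quotient map $\bigoplus Z_i\to(\bigoplus Z_i)/Z$. Then $\sum qz_i=0$, so Lemma~\ref{diff} applies to the functions $q\hat z_i$. By \eqref{red}, $q$ is injective on each $Z_i$. A homomorphism that stays near a linear subspace takes values in it. Therefore each $z_i$ is close to a homomorphism $\lambda_i\colon H_0\to Z_i$, and $\lambda=(\lambda_i)$ takes values in $Z$. So $\Theta$ is close to the homomorphism $x\mapsto\beta(x)\lambda(x)$.
\end{proof}

\begin{cor}\label{datum}
Let $S$ and $S'$ satisfy the conditions of Theorem~\ref{vsp}. Their quotient systems are quasi-isometric if and only if their Lie data are isomorphic.
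\end{cor}

\begin{proof}
The inclusion $P_i\to N_i$ extends to a quasi-isometry $Q_i\to N_i$. The product of these maps sends $H$ to within finite Hausdorff distance of $\bH$, and likewise for $S'$. Isomorphisms $N_i\to N_i'$ are quasi-isometries, so isomorphic Lie data give quasi-isometric quotient systems.

Conversely, given the $\theta_i$, restrict their product to $H_0$, map to $\prod N_i'$, and move each image point a bounded distance into $\bH'$. The resulting map $\Theta\colon H_0\to\bH'$ is proper and coarsely onto, and it satisfies the hypotheses of Proposition~\ref{nil}. A homomorphism $\beta$ close to $\Theta$ embeds $H_0$ as a cocompact lattice, so it extends to an isomorphism $\bH\to\bH'$.

By \eqref{fib}, $p_i\beta(K_i)$ is bounded and hence trivial. Since $K_i$ is a lattice in $\ker(\bH\to N_i)$, the isomorphism induces epimorphisms $N_i\to N_i'$ whose product maps $\bH$ onto $\bH'$. By symmetry $\dim N_i=\dim N_i'$, so these are isomorphisms.
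\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{C}]
Pass to the finite-index subgroups $S\times\Z^k$ and $S'\times\Z^{k'}$ of Subsection~\ref{s2.2}. If $n=0$ or $n'=0$, the statement follows by comparing growth. Otherwise combine Theorem~\ref{B} and Corollary~\ref{datum}.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{coab}]
By the spanning hypothesis, $\ker\chi$ projects to a finite-index subgroup of each $F_i\times F_j$. It is a full subdirect product of its projections, so Theorem~\ref{vsp} applies. Its Lie datum is abelian, with $\fn_i=V_i$ and $\fh$ the kernel of the sum map $\bigoplus V_i\to\R^r$. So (i) and (ii) are equivalent by Theorem~\ref{C}. Clearly (iii) implies (i).

Assume (ii). The conditions $aV_i\subseteq V_i'$ are linear with rational coefficients, so we may take $a$ rational. Choose finite-index subgroups $P_i\le\chi(F_i)$ with $aP_i\le\chi'(F_i')$. Let $E_i\le F_i$ and $E_i'\le F_i'$ be the preimages of $P_i$ and $aP_i$. After shrinking $P_i$, both have rank greater than $\dim V_i$.

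For any epimorphism from a finitely generated free group onto $\Z^d$, there is a free basis whose image is a prescribed basis of $\Z^d$ followed by zeros. Taking the exponent sum of the last basis element modulo $t$, we see that $E_i$ has a subgroup of any index $t$ that still maps onto $P_i$. The same holds for $E_i'$. So we may arrange that $E_i$ and $E_i'$ have equal rank. The same normal form then gives isomorphisms $E_i\to E_i'$ covering $a$. Their product maps $\ker\chi\cap\prod E_i$ onto $\ker\chi'\cap\prod E_i'$, which proves (iii).
\end{proof}

\section{Rigidity for products of surface groups}\label{s8}

We finish with Theorem~\ref{D}. We use the theorem, completed by Markovic \cite{Mar06}, that a uniformly quasisymmetric group of orientation-preserving homeomorphisms of the circle is quasisymmetrically conjugate into $\mathrm{PSL}_2(\R)$. Equivalently, a quasi-action on $\Hy$ that preserves the orientation of the boundary is quasi-conjugate to an isometric action.

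\begin{proof}[\bf Proof of Theorem~\ref{D}]
\textbf{Step 1: actions on the factors.} Let $\zeta\colon\Lambda\to S$ be a quasi-isometry with coarse inverse $\bar\zeta$. The maps $s\mapsto\zeta(\lambda\bar\zeta(s))$, $\lambda\in\Lambda$, are quasi-isometries of $S$ with uniform constants. Theorem~\ref{A} gives permutations $\sigma_\lambda$ and uniform quasi-isometries $\psi_{\lambda,i}$.

Inequality \eqref{eA} determines the permutation, since the $L_i$ are infinite. It determines the factor maps up to bounded error, since $S$ projects onto each $G_i$. So $\lambda\mapsto\sigma_\lambda$ is a homomorphism, and its kernel quasi-acts coboundedly on each $G_i$.

Hence there are a finite-index subgroup $\Lambda_0$, homomorphisms $\rho_i\colon\Lambda_0\to\mathrm{PSL}_2(\R)$, and quasi-isometries $\eta_i\colon G_i\to\Hy$ such that $\eta_i\psi_{\lambda,i}$ is uniformly close to $\rho_i(\lambda)\eta_i$. In particular,
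\begin{equation}\label{orbit}
\sup_{\lambda\in\Lambda_0}d\bigl(\rho_i(\lambda)\,\eta_i(\zeta(1)_i),\ \eta_i(\zeta(\lambda)_i)\bigr)<\infty .
\end{equation}

\textbf{Step 2: discreteness.} Let $E$ be the closure of $\rho_i(\Lambda_0)$, which acts coboundedly. Put $q=\pi_i\bar\eta_i\colon\Hy\to Q_i$, where $\bar\eta_i$ is a coarse inverse of $\eta_i$. This map is coarsely Lipschitz and has unbounded image. By the uniformity in Lemma~\ref{descend}, there is $C$ such that
\begin{equation}\label{inv}
d(q(ex),q(ey))\le C\,d(q(x),q(y))+C
\end{equation}
for all $x,y\in\Hy$ and $e\in\rho_i(\Lambda_0)$. After enlarging $C$, this holds for all $e\in E$.

Suppose $E$ is not discrete. It normalizes its own nonzero Lie algebra. So either $E=\mathrm{PSL}_2(\R)$, or $E$ preserves a point, a geodesic, or a boundary point. By coboundedness, in every possible case there is a boundary point whose stabilizer $E_\infty$ acts coboundedly. Place this point at infinity in the upper half-plane.

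For $1\ne l\in L_i$, the map $q$ is bounded on the quasi-geodesic $\eta_i(\langle l\rangle)$. It is therefore bounded on a geodesic, and hence on a downward vertical ray $\ell$. Given any vertical segment, some element of $E_\infty$ moves its lower endpoint within a fixed distance of a point far down $\ell$. Upward vertical rays approach each other, so the whole translated segment lies in a fixed neighborhood of $\ell$. By \eqref{inv}, the $q$-images of vertical segments have uniformly bounded diameter. Any two upward vertical rays come within distance one, so $q$ is bounded. This contradiction shows that $\rho_i(\Lambda_0)$ is a cocompact Fuchsian group.

\textbf{Step 3: conclusion.} After shrinking $\Lambda_0$, each $\rho_i(\Lambda_0)$ is a surface group. Let $S'$ be the image of $\rho=(\rho_1,\dots,\rho_n)$. By \eqref{orbit}, $\zeta(\ker\rho)$ is bounded in $\prod G_i$, so $\ker\rho$ is finite.

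There are infinitely many $\lambda\in\Lambda_0$ with $\zeta(\lambda)$ in a fixed neighborhood of $L_i$. By \eqref{orbit} and discreteness, $(\rho_j(\lambda))_{j\ne i}$ takes finitely many values on them. So $\bigcap_{j\ne i}\ker\rho_j$ is infinite, and $S'$ is full.

If $S$ is finitely presented, then so is the quasi-isometric group $S'$. The last assertion now follows from Theorem~\ref{B} and Corollary~\ref{datum}.
\end{proof}

\appendix
\section{Estimates in hyperbolic spaces}

The two lemmas below were used in Section~\ref{s4}. All points lie in a $\delta$-hyperbolic space.

\begin{lemma}\label{app1}
Let $(y_t)$ and $(y_t')$ be $\kappa$-Lipschitz sequences starting at $y$. Suppose that for $t\ge R_1$ we have $d(y,y_t)\ge ct/2$, $d(y,y_t')\ge ct/2$, and $(y_t|y_t')_y\le ct/8$. Then $\limsup_s(y_s|y_s')_y$ is bounded in terms of $\kappa$, $c$, $\delta$, and $R_1$.
\end{lemma}

\begin{proof}
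Choose a positive integer $l$ with $cl/2\ge\delta$. We claim that
\[
(y_t|y_s)_y\ge ct/2-\kappa l-\delta\qquad\text{for }s\ge t\ge R_1 .
\]
If $s\le t+l$, then $(y_t|y_s)_y\ge d(y,y_t)-d(y_t,y_s)\ge ct/2-\kappa l$. Otherwise, induction on $s-t$ gives $(y_{t+l}|y_s)_y\ge ct/2-\kappa l$, and the claim follows from \eqref{hyp}. The same bound holds for $(y_t')$.

Fix $t\ge R_1$ with $ct/2-\kappa l-\delta>ct/8+2\delta$. For $s\ge t$, inequality \eqref{hyp} gives
\[
\min\{(y_t|y_s)_y,\ (y_s|y_s')_y,\ (y_s'|y_t')_y\}\le(y_t|y_t')_y+2\delta\le ct/8+2\delta .
\]
The first and third terms exceed the right side, so $(y_s|y_s')_y\le ct/8+2\delta$.
\end{proof}

We call $y$ a \emph{$C$-center} of three sequences $(y^a_t)$, $a=1,2,3$, if $d(y,y^a_t)\to\infty$ for each $a$, and $\limsup_t(y^a_t|y^b_t)_y<C$ for $a\ne b$.

\begin{lemma}\label{app2}
Let $y$ and $z$ be $C$-centers of $(y^a_t)$ and $(z^a_t)$, respectively, and suppose that $\sup_{a,t}d(y^a_t,z^a_t)<\infty$. Then $d(y,z)\le2C+3\delta$.
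\end{lemma}

\begin{proof}
Fix $t$ so large that all the products in the definition are less than $C$ and $(y^a_t|z^a_t)_y\ge d(y,z)$ for each $a$. By \eqref{hyp}, at most one $a$ has $(y^a_t|z)_y\ge C+\delta$, and at most one has $(z^a_t|y)_z\ge C+\delta$. For a remaining index $a$,
\[
(z^a_t|z)_y=d(y,z)-(z^a_t|y)_z>d(y,z)-C-\delta .
\]
So \eqref{hyp} gives $C+\delta>(y^a_t|z)_y\ge d(y,z)-C-2\delta$.
\end{proof}

\end{document}
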